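# Interval diffeomorphisms, quasisymmetry and non-amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study amenability of the diffeomorphism groups of the interval and of the line, regarded as topological groups. It is known that the corresponding groups of increasing homeomorphisms are amenable. We show that $\mathrm{Diff}^r_+[0,1]$ and $\mathrm{Diff}^r_+(\mathbb R)$ are not amenable for any $1\le r\le\infty$, the case $r=1$ being the strongest. On the interval no control of the derivative is needed: the obstruction persists in the quasisymmetric topology. It is an inequality between six smooth diffeomorphisms and six bounded functions on the unit ball of a space of operators, derived from the Gelfand–Fuks cocycle. Our results also apply to symmetric and to piecewise linear homeomorphisms.

## 1. Introduction

We determine for which $r$ the group $G=\mathrm{Diff}^r_+[0,1]$ of increasing $C^r$ diffeomorphisms, with its $C^r$ topology, is amenable. The question is whether there is a mean $\mathsf m$ such that

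$$
\mathsf m\big(x\mapsto\Phi(gx)\big)=\mathsf m(\Phi)\tag{1}
$$

for all $g\in G$ and all bounded right uniformly continuous functions $\Phi$ on $G$. Equivalently, we ask whether every continuous action of $G$ on a nonempty compact space preserves a probability measure.

For $r=0$ the answer is yes: by a theorem of Pestov (1998), every such action even has a fixed point. For $r\ge1$ the usual obstructions are unavailable. The action on $[0,1]$ fixes the endpoints, and the derivative takes values in a commutative group. Non-amenable subgroups do not decide the matter either, because amenability of a topological group does not pass to its subgroups. Indeed, the amenable group of homeomorphisms contains free groups and Thompson's group $F$. For this reason the recent proof that $F$ is not amenable (OpenAI, 2026) does not by itself answer the question.

The case $r=1$ is the most demanding. A weaker topology leaves fewer uniformly continuous functions with which to contradict (1). In the $C^1$ topology such a function must be insensitive to every perturbation whose derivative is close to one, even if the perturbation acts at all scales at once.

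As our main contribution, we construct functions of this kind that contradict (1). They are insensitive to more than is required, namely to every perturbation that is close to the identity and has a nearly conformal extension to the disc. Such perturbations need not be absolutely continuous. It follows that $\mathrm{Diff}^r_+[0,1]$ is amenable only for $r=0$. An averaging argument gives the same answer on the line, where the topology controls perturbations only on compact sets.

Section 2 fixes notation, recalls the action on an operator ball that we use, and reviews earlier work. Section 3 states the results, and Section 4 applies them to two further classes of groups. Section 5 discusses their limits. The proofs are in Section 6, except for those of two technical lemmas, which are in the appendix.

## 2. Preparation for the Main Results

### 2.1. Notation

We write $\mathbb T=\mathbb R/\mathbb Z$ and identify it with the boundary of the unit disc $\mathbb D$. An increasing homeomorphism of $[0,1]$ is regarded as a homeomorphism of $\mathbb T$ that fixes $0$. For an open interval $A$, the group of smooth diffeomorphisms with compact support in $A$ is $\mathrm{Diff}^\infty_c(A)$. The group $\mathrm{Diff}^r_+(\mathbb R)$ carries the topology of $C^r$ convergence on compact sets.

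Vector fields on $\mathbb T$ are identified with smooth real functions, with bracket $[v,w]=vw'-v'w$. The flow of $v$ is $(g^v_t)_{t\in\mathbb R}$, and its Fourier coefficients are $\hat v(k)$.

The operator norm is $\|\cdot\|$ and the trace norm is $\|\cdot\|_1$. We use the following standard fact. If uniformly bounded operators $S_n$ tend to $0$ strongly, then

$$
\|S_nC\|\to0\ \text{ for compact }C,\qquad \|S_nB\|_1\to0\ \text{ for trace-class }B.\tag{2}
$$

### 2.2. Amenability of topological groups

A bounded function $\Phi:G\to\mathbb R$ on a topological group is *right uniformly continuous* if $\sup_x|\Phi(ux)-\Phi(x)|\to0$ as $u$ tends to the identity. The group is *amenable* if the space of these functions carries a positive normalized linear functional satisfying (1). For a discrete group this is the usual notion. See Grigorchuk and de la Harpe (2017) for equivalent definitions.

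We use only one consequence of the definition. Suppose that there are bounded right uniformly continuous functions $\Phi_1,\dots,\Phi_k$, elements $h_1,\dots,h_k\in G$ and a number $\kappa>0$ with

$$
\sum_{i=1}^k\big(\Phi_i(h_ix)-\Phi_i(x)\big)\ge\kappa\qquad\text{for all }x\in G.\tag{3}
$$

Then $G$ is not amenable, since an invariant mean would give the left side the value $0$.

**Example 1** (the $C^1$ group). For $G=\mathrm{Diff}^1_+[0,1]$, right uniform continuity means that $\Phi(ux)-\Phi(x)$ is small, uniformly in $x$, whenever $\|\log u'\|_\infty$ is small. No bound on the derivative of $x$ may be used.

### 2.3. Quasisymmetric maps and the operator ball

Let $\mathrm{QS}$ be the group of orientation-preserving homeomorphisms of $\mathbb T$ that extend quasiconformally to $\mathbb D$. Let $K(u)=K(u^{-1})\ge1$ be the infimum of the dilatations of such extensions. For $\varepsilon>0$ put

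$$
U_\varepsilon=\Big\{u\in\mathrm{QS}:\ \log K(u)<\varepsilon,\ \ \sup_{s}\operatorname{dist}(u(s),s)<\varepsilon\Big\}.
$$

These sets are closed under inversion. We say that $u\to\mathrm{id}$ *quasisymmetrically* if $u$ eventually lies in every $U_\varepsilon$.

If $u$ is bi-Lipschitz, its radial extension to $\mathbb D$ has singular values $1$ and $u'$. Hence

$$
\log K(u)\le\|\log u'\|_\infty.\tag{4}
$$

In particular, a bi-Lipschitz homeomorphism of $[0,1]$ lies in $U_\varepsilon$ once $\|\log u'\|_\infty$ is small enough.

Let $H$ be the Hilbert space of complex functions on $\mathbb T$, modulo constants, for which $\|f\|^2=\sum_n|n||\hat f(n)|^2$ is finite. It has the orthonormal basis $e_n(s)=|n|^{-1/2}e^{2\pi ins}$, $n\ne0$. Let $H_+$ and $H_-$ be the closed spans of the $e_n$ with $n>0$ and with $n<0$. Let $J$ be the operator equal to $\pm1$ on $H_\pm$.

**Theorem 1** (Nag and Sullivan, 1995, Sections 3 and 4; Ahlfors, 1966, Chapter I, for the constant). *For $u\in\mathrm{QS}$, the map $f\mapsto f\circ u^{-1}$ on continuous elements of $H$ extends to a bounded operator $T_u$. The map $u\mapsto T_u$ is a representation, and*

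$$
\|T_u\|^2\le K(u),\qquad T_u^*JT_u=J.
$$

We recall the reason. Up to normalization, $\|f\|^2$ is the least Dirichlet integral of an extension of $f$ to $\mathbb D$, and $\langle Jf,f\rangle$ is the integral of the Jacobian of any extension of finite energy. Composition with a $K$-quasiconformal map multiplies the Dirichlet integral by at most $K$ and preserves the integral of the Jacobian.

Since $T_u$ is invertible, Theorem 1 also gives

$$
T_u^*=JT_{u^{-1}}J,\qquad T_uJT_u^*=J.\tag{5}
$$

Write $T_u=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ with respect to $H_+\oplus H_-$. Then $a^*a=1+c^*c$ and $aa^*=1+bb^*$. So $a$ is invertible, and $(a^{-1}b)(a^{-1}b)^*=1-(a^*a)^{-1}$ shows that $\|a^{-1}b\|<1$.

The *operator ball* is

$$
\mathcal B=\{Z:H_+\to H_-\ \text{linear},\ \|Z\|\le1\}.
$$

For $Z\in\mathcal B$ the operator $a+bZ$ is invertible, so $T_u$ maps the graph of $Z$ onto the graph of

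$$
u\cdot Z=(c+dZ)(a+bZ)^{-1}.\tag{6}
$$

An operator is a contraction exactly when the form $\langle Jf,f\rangle$ is nonnegative on its graph, and $T_u$ preserves this form. Thus (6) defines a left action of $\mathrm{QS}$ on $\mathcal B$.

For a trace-class operator $B:H_-\to H_+$ we define

$$
F_B(Z)=\operatorname{Im}\operatorname{Tr}(BZ),\qquad Z\in\mathcal B.
$$

This function is bounded by $\|B\|_1$.

### 2.4. Previous and related work

Shavgulidze (2009) announced a mean on a group of interval diffeomorphisms with Hölder derivative, invariant under $C^3$ diffeomorphisms tangent to the identity at the endpoints. It was meant as a step towards amenability of $F$; see Moore (2011) for the problems with the argument. Akhmedov (2013, Section 5) takes the opposite view. He describes $\mathrm{Diff}^{1+\epsilon}_+[0,1]$ as non-amenable, without proof and with a warning that the notion is delicate for such groups. We know of no published proof of non-amenability for any $r\ge1$.

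The closest proved result is the non-amenability of the discrete group $F$ (OpenAI, 2026; see also Kim and Lodha, 2026, and Juschenko, 2026). Its proof colors finite subsets of the interval by a recursion that applies a Lipschitz map, with constant greater than one, at every scale. That construction gives no uniform control under perturbations acting at all scales. We use neither the result nor the method.

Several of our ingredients are classical. Linear fractional transformations of the operator ball go back to Krein (1964). The action of circle diffeomorphisms on $H$, and the trace formula for the cocycle of Gelfand and Fuks (1968), appear in Segal (1981). The extension to $\mathrm{QS}$ is due to Nag and Sullivan (1995).

The principle that a nontrivial class with a bounded primitive obstructs amenability comes from Gromov (1991); see Frigerio and Sisto (2023, Proposition 5.1). McMullen (2000) found bounded primitives on Teichmüller spaces of finite type. Gal and Kędra (2022, Section 6) tested the principle on the commutator subgroup of $F$, whose cohomology turned out to give no obstruction. Our argument depends on a primitive that is both bounded and uniformly continuous in a very weak topology.

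## 3. Main Results

### 3.1. An inequality on the operator ball

A finite-dimensional model explains the argument. Suppose that a Lie group acts smoothly on a compact manifold, and write $D_v$ for differentiation along the element $v$ of its Lie algebra. Suppose that there are smooth functions $\theta_v$, linear in $v$, such that

$$
D_v\theta_w-D_w\theta_v-\theta_{[v,w]}=\omega(v,w)\tag{7}
$$

is constant on the manifold. If $\sum_j[v_j,w_j]=0$, then summing (7) expresses the constant $\sum_j\omega(v_j,w_j)$ as a sum of derivatives. An invariant probability measure gives derivatives mean zero, so it can exist only if this constant vanishes.

We show that (7) holds on $\mathcal B$, with $\omega$ the Gelfand–Fuks cocycle. We also show that three pairs of vector fields, supported in any given interval, make the constant positive. Replacing derivatives by difference quotients leads to the following statement.

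**Theorem 2.** *Let $A\subset(0,1)$ be a nonempty open interval. There exist $g_1,\dots,g_6\in\mathrm{Diff}^\infty_c(A)$, trace-class operators $B_1,\dots,B_6:H_-\to H_+$ and $\varepsilon>0$ such that*

$$
\sum_{i=1}^6\Big(F_{B_i}(u_ig_i\cdot Z)-F_{B_i}(Z)\Big)\ge1\tag{8}
$$

*for all $Z\in\mathcal B$ and all $u_1,\dots,u_6\in U_\varepsilon$.*

The next proposition allows the perturbations $u_i$ in (8), and it turns (8) into a statement about topological groups.

**Proposition 3.** *For every trace-class $B:H_-\to H_+$,*

$$
\sup_{Z\in\mathcal B}\big|\operatorname{Tr}B(u\cdot Z-Z)\big|\to0\qquad\text{as }u\to\mathrm{id}\text{ quasisymmetrically.}
$$

**Corollary 4.** *Let $G$ be a topological group and $\pi:G\to\mathrm{QS}$ a homomorphism. Assume that*

1. *$\pi^{-1}(U_\eta)$ is a neighborhood of the identity for every $\eta>0$;*
2. *for some nonempty open interval $A\subset(0,1)$, the image $\pi(G)$ meets $U_\eta g$ for every $g\in\mathrm{Diff}^\infty_c(A)$ and every $\eta>0$.*

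*Then $G$ is not amenable.*

**Example 1** (continued). By (4), the inclusion of $\mathrm{Diff}^1_+[0,1]$ in $\mathrm{QS}$ satisfies both conditions. Hence $\mathrm{Diff}^1_+[0,1]$ is not amenable. Neither is any dense subgroup of it, in any group topology that is at least as fine as the $C^1$ topology. This covers real-analytic diffeomorphisms, and it covers dense subgroups with the discrete topology.

Theorem 2 also rules out almost invariant probability distributions, even if the translations may be corrected by small errors that depend on the sample.

**Corollary 5.** *Let $g_i$, $B_i$ and $\varepsilon$ be as in Theorem 2, and put $\kappa=\big(2\sum_i\|B_i\|_1\big)^{-1}$. Let $x,u_1,\dots,u_6$ be jointly distributed random elements of $\mathrm{Diff}^1_+[0,1]$, with $u_i\in U_\varepsilon$ almost surely. Then for some $i$ the laws of $u_ig_ix$ and $x$ are at total variation distance at least $\kappa$.*

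### 3.2. Diffeomorphisms of the line

A diffeomorphism of $\mathbb R$ that is close to the identity may be arbitrary outside a compact set, so Corollary 4 does not apply directly. We deal with this by restricting to a window whose endpoints are averaged.

**Theorem 6.** *Let $G$ be a topological group and $\pi:G\to\mathrm{Diff}^1_+(\mathbb R)$ a continuous homomorphism. If the closure of $\pi(G)$ contains $\mathrm{Diff}^\infty_c(A)$ for some nonempty open interval $A$, then $G$ is not amenable.*

**Corollary 7.** *Let $r\in\{0,1,2,\dots,\infty\}$. Each of the groups $\mathrm{Diff}^r_+[0,1]$ and $\mathrm{Diff}^r_+(\mathbb R)$ is amenable if and only if $r=0$.*

The case $r=0$, that of homeomorphisms, is Pestov's (1998) theorem. The other cases follow from Corollary 4 and Theorem 6, with $\pi$ the inclusion.

## 4. Groups of homeomorphisms that are not differentiable

### 4.1. Symmetric homeomorphisms

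The *symmetric* homeomorphisms of $\mathbb T$ are the quasisymmetric limits of smooth diffeomorphisms. They form a topological group $\mathrm{Sym}$, whose basic neighborhoods of the identity are the sets $U_\varepsilon\cap\mathrm{Sym}$ (Gardiner and Sullivan, 1992). They can be singular with respect to Lebesgue measure (Carleson, 1967).

The whole group is non-amenable simply because it preserves no probability measure on $\mathbb T$. Corollary 4, after a rotation if necessary, shows that fixing part of the circle does not restore amenability.

**Corollary 8.** *The subgroup of $\mathrm{Sym}$ that fixes a given point is not amenable. Neither is the subgroup that fixes every point of a given proper closed arc.*

### 4.2. Piecewise linear homeomorphisms

Apply (3) to a discrete group, with $\Phi_i(x)=F_{B_i}(x\cdot0)$, where $0\in\mathcal B$ is the zero operator. This gives a form of non-amenability that is stable under perturbation of the generators.

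**Corollary 9.** *With $g_i$ and $\varepsilon$ as in Theorem 2, any six maps $h_i\in U_\varepsilon g_i$ generate a group that is not amenable as a discrete group. In particular, there is a nonempty open subset of $(\mathrm{Diff}^1_+[0,1])^6$ all of whose elements generate non-amenable groups.*

Let $h_i$ be the piecewise linear interpolation of $g_i$ on a fine grid. Then $h_i'/g_i'$ is uniformly close to one, so $h_i\in U_\varepsilon g_i$ by (4). Groups of piecewise linear homeomorphisms of $[0,1]$ contain no non-abelian free subgroups (Brin and Squier, 1985). Free subgroups therefore do not account for Corollary 9.

The existence of non-amenable piecewise linear groups is already known from the theorem on $F$. What is new here is that one finite tuple forces non-amenability on all of its approximations.

## 5. Discussion and Future Work

### 5.1. Thompson's group is not covered

The slopes of elements of $F$ are powers of two, so they cannot approximate a nonconstant continuous derivative uniformly. Our argument thus gives no new proof that $F$ is non-amenable. We do not know whether some conjugate of $F$ by a homeomorphism meets all six sets $U_\varepsilon g_i$.

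### 5.2. Constants and weaker topologies

The vector fields behind Theorem 2 are explicit, but we have not computed the time for which they flow or the value of $\varepsilon$. We also do not determine which group topologies between the uniform and the quasisymmetric one make $\mathrm{Diff}^\infty_c((0,1))$ amenable.

## 6. Proofs

### 6.1. Proofs of Proposition 3, Corollaries 4 and 5, and Theorem 6

Theorem 2 is proved in Section 6.2. Of the results in this subsection, that proof uses only Lemma 1 and Proposition 3.

**Lemma 1.** *As $u\to\mathrm{id}$ quasisymmetrically, the off-diagonal blocks $b$ and $c$ of $T_u$ tend to $0$ in operator norm, and both $T_u$ and $T_u^*$ tend to $1$ strongly.*

The lemma is proved in the appendix.

**Proof of Proposition 3.** Let $Z'=u\cdot Z$. By (6) we have $Z'(a+bZ)=c+dZ$, which we rewrite as

$$
Z'-Z=Z'(1-a)+(d-1)Z+c-Z'bZ.
$$

By cyclicity of the trace,

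$$
\operatorname{Tr}B(Z'-Z)=\operatorname{Tr}\big((1-a)BZ'\big)+\operatorname{Tr}\big(B(d-1)Z\big)+\operatorname{Tr}(Bc)-\operatorname{Tr}(BZ'bZ).\tag{9}
$$

Both $Z$ and $Z'$ are contractions, so

$$
|\operatorname{Tr}B(Z'-Z)|\le\|(1-a)B\|_1+\|B(d-1)\|_1+(\|b\|+\|c\|)\,\|B\|_1.\tag{10}
$$

The right side does not depend on $Z$. By Lemma 1, $a\to1$ and $d^*\to1$ strongly, and their norms are at most $K(u)^{1/2}$. The first two terms therefore tend to $0$ by (2), where for the second we use $\|B(d-1)\|_1=\|(d^*-1)B^*\|_1$. The third term tends to $0$ by Lemma 1. ∎

**Proof of Corollary 4.** Take $g_i$, $B_i$ and $\varepsilon$ from Theorem 2, and put $\Phi_i(x)=F_{B_i}(\pi(x)\cdot0)$. These functions are bounded. They are right uniformly continuous by condition 1 and Proposition 3. By condition 2 there are $h_i\in G$ with $\pi(h_i)\in U_\varepsilon g_i$. Then (8), at $Z=\pi(x)\cdot0$, is (3) with $\kappa=1$. ∎

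**Proof of Corollary 5.** The functions $\Phi_i(x)=F_{B_i}(x\cdot0)$ are continuous and bounded by $\|B_i\|_1$. Let $\tau_i$ be the total variation distance between the laws of $u_ig_ix$ and $x$. Taking expectations in (8) gives $1\le\sum_i2\|B_i\|_1\tau_i$, so $\max_i\tau_i\ge\kappa$. ∎

**Proof of Theorem 6.** After shrinking $A$ and conjugating by a translation, we may assume that $A\subset(0,1)$. Take $g_i$, $B_i$ and $\varepsilon$ from Theorem 2. Extend the $g_i$ to $\mathbb R$ by the identity, and write $F_i=F_{B_i}$.

For an interval $W=[p,q]$, let $\lambda_W(s)=p+(q-p)s$. For $x\in\mathrm{Diff}^1_+(\mathbb R)$ define

$$
x_W=\lambda_W^{-1}\circ x\circ\lambda_{x^{-1}W}\in\mathrm{Diff}^1_+[0,1].
$$

Then

$$
(yx)_{yW}=y_{yW}\,x_W.\tag{11}
$$

Let $\mathcal W$ be the set of windows with $|p|<\eta$ and $|q-1|<\eta$. We choose $\eta<1/4$ so small that, for all $W\in\mathcal W$ and all $i$, the support of $g_i$ lies in $W$ and $(g_i)_W\in U_\varepsilon g_i$. This is possible by (4), because $(g_i)_W\to g_i$ in $C^1$ as $(p,q)\to(0,1)$.

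Fix a continuous probability density $\rho(p,q)$ with compact support in $\mathcal W$, and define the bounded functions

$$
\Phi_i(x)=\iint F_i(x_W\cdot0)\,\rho(p,q)\,dp\,dq.
$$

The integrand is continuous, by Proposition 3 and the $C^1$ continuity of $W\mapsto x_W$. Since $g_iW=W$, equation (11) gives $(g_ix)_W=(g_i)_Wx_W$. Integrating (8) at $Z=x_W\cdot0$, we obtain

$$
\sum_{i=1}^6\big(\Phi_i(g_ix)-\Phi_i(x)\big)\ge1\qquad\text{for all }x.\tag{12}
$$

Next we check right uniform continuity. In the integral for $\Phi_i(ux)$, substitute $uW$ for the window. By (11),

$$
\Phi_i(ux)=\iint F_i\big(u_{uW}\cdot(x_W\cdot0)\big)\,\rho_u(p,q)\,dp\,dq,
$$

where $\rho_u(p,q)=\rho(u(p),u(q))\,u'(p)\,u'(q)$. Therefore

$$
|\Phi_i(ux)-\Phi_i(x)|\le\|B_i\|_1\,\|\rho_u-\rho\|_{L^1}+\sup_{W\in\mathcal W}\ \sup_{Z\in\mathcal B}|F_i(u_{uW}\cdot Z)-F_i(Z)|.
$$

Let $u\to\mathrm{id}$ in $C^1$ on $[-1,2]$. Since $u$ is increasing, $\rho_u$ is eventually supported in $[-1,2]^2$, and it converges uniformly to $\rho$. So the first term tends to $0$. The derivative of $u_{uW}$ is $(u'\circ\lambda_W)\,|W|/|uW|$, which tends to $1$ uniformly on $[0,1]$ and uniformly in $W\in\mathcal W$. So the second term tends to $0$ by (4) and Proposition 3. Neither term depends on $x$.

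Finally, choose $h_i\in G$ with $\pi(h_i)g_i^{-1}$ so close to the identity that $|\Phi_i(\pi(h_i)x)-\Phi_i(g_ix)|\le1/12$ for all $x$. By (12), the functions $\Phi_i\circ\pi$ and the elements $h_i$ satisfy (3) with $\kappa=1/2$. ∎

### 6.2. Proof of the main theorem, Theorem 2

For a vector field $v$, the generator of the group $T_{g^v_t}$ acts on smooth functions by $X_vf=-vf'$. Direct computation gives

$$
[X_v,X_w]=-X_{[v,w]},\qquad \langle X_ve_n,e_m\rangle=-2\pi i\operatorname{sgn}(n)\sqrt{|mn|}\;\hat v(m-n).\tag{13}
$$

Write $X_v=\begin{pmatrix}\alpha_v&\beta_v\\\gamma_v&\delta_v\end{pmatrix}$ with respect to $H_+\oplus H_-$.

Call a matrix *rapidly decreasing* if its entries are $O((|m|+|n|)^{-N})$ for every $N$. Such a matrix defines a trace-class operator. In the off-diagonal blocks we have $|m-n|=|m|+|n|$, so $\beta_v$ and $\gamma_v$ are rapidly decreasing. The entries of $\alpha_v$ and $\delta_v$ are $O(\sqrt{|mn|}\,(1+|m-n|)^{-N})$ for every $N$. Hence the products $\alpha_v\beta_w$ and $\beta_w\delta_v$ are rapidly decreasing too.

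We define

$$
\theta_v=F_{\beta_v},
$$

a bounded function on $\mathcal B$ that depends linearly on $v$. The proof has four steps. The first needs the following lemma, which is proved in the appendix.

**Lemma 2.** *Let $v$ and $w$ be vector fields, and let $a_t,b_t,c_t,d_t$ be the blocks of $T_{g^v_t}$. As $t\to0$:*

1. *$b_t/t\to\beta_v$ and $c_t/t\to\gamma_v$ in operator norm;*
2. *$(a_t-1)\beta_w/t\to\alpha_v\beta_w$ and $\beta_w(d_t-1)/t\to\beta_w\delta_v$ in trace norm.*

**Step 1: differentiation, uniformly on the ball.** Put $Z_t=g^v_t\cdot Z$. Apply (9) with $B=\beta_w$ and divide by $t$. By Lemma 2,

$$
\frac{\operatorname{Tr}\beta_w(Z_t-Z)}{t}=-\operatorname{Tr}(\alpha_v\beta_wZ_t)+\operatorname{Tr}(\beta_w\delta_vZ)+\operatorname{Tr}(\beta_w\gamma_v)-\operatorname{Tr}(\beta_wZ_t\beta_vZ)+o(1),
$$

where the error is uniform in $Z\in\mathcal B$.

We may replace $Z_t$ by $Z$ on the right, again with a uniformly small error. For the first term this is Proposition 3, since $g^v_t\to\mathrm{id}$ quasisymmetrically by (4). For the last term the error is $\operatorname{Tr}\big(\beta_vZ\beta_w(Z_t-Z)\big)$. By (10) with $B=\beta_vZ\beta_w$, its modulus is at most

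$$
\|(1-a_t)\beta_v\|_1\|\beta_w\|+\|\beta_v\|\,\|\beta_w(d_t-1)\|_1+(\|b_t\|+\|c_t\|)\,\|\beta_v\|_1\|\beta_w\|.
$$

This bound does not depend on $Z$, and it tends to $0$ by Lemma 2.

Taking imaginary parts, we conclude that $t^{-1}\big(\theta_w(g^v_t\cdot Z)-\theta_w(Z)\big)$ converges uniformly on $\mathcal B$ to

$$
D_v\theta_w(Z):=\operatorname{Im}\Big[\operatorname{Tr}(\beta_w\gamma_v)+\operatorname{Tr}\big((\beta_w\delta_v-\alpha_v\beta_w)Z\big)-\operatorname{Tr}(\beta_wZ\beta_vZ)\Big].\tag{14}
$$

**Step 2: the cocycle identity.** Subtract from (14) the same expression with $v$ and $w$ exchanged. The terms quadratic in $Z$ cancel, by cyclicity of the trace. The coefficient of $Z$ becomes

$$
\beta_w\delta_v-\alpha_v\beta_w-\beta_v\delta_w+\alpha_w\beta_v.
$$

This is minus the upper right block of $[X_v,X_w]$, so it equals $\beta_{[v,w]}$ by (13). Thus (7) holds on all of $\mathcal B$, with

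$$
\omega(v,w)=\operatorname{Im}\operatorname{Tr}(\beta_w\gamma_v-\beta_v\gamma_w).
$$

To evaluate this constant, use (13) and the identity $\sum_{m=1}^{k-1}m(k-m)=(k^3-k)/6$. They give

$$
\operatorname{Tr}(\beta_w\gamma_v)=4\pi^2\sum_{m,l\ge1}ml\,\hat w(m+l)\,\hat v(-m-l)=\frac{2\pi^2}{3}\sum_{k\ge1}(k^3-k)\,\hat w(k)\,\hat v(-k).
$$

Subtracting the expression with $v$ and $w$ exchanged extends the last sum to all $k\in\mathbb Z$. By Parseval's identity,

$$
\sum_{k\in\mathbb Z} k^3\hat w(k)\hat v(-k)=\frac{i}{8\pi^3}\int_0^1vw''',\qquad \sum_{k\in\mathbb Z} k\,\hat w(k)\hat v(-k)=-\frac{i}{2\pi}\int_0^1vw'.
$$

Hence

$$
\omega(v,w)=\frac1{12\pi}\int_0^1v\,(w'''+4\pi^2w')\,ds.\tag{15}
$$

**Step 3: three pairs of vector fields.** Choose a real $\varphi\in C^\infty_c(A)$ with $\int\varphi=6\pi$. Choose a real $\chi\in C^\infty_c(A)$ equal to $1$ on a neighborhood of the support of $\varphi$. Put

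$$
(v_1,w_1)=(\varphi,\ s^3\chi),\qquad(v_2,w_2)=(-2s\varphi,\ s^2\chi),\qquad(v_3,w_3)=(s^2\varphi,\ s\chi).
$$

The three brackets are

$$
[v_1,w_1]=3s^2\varphi-s^3\varphi',\qquad[v_2,w_2]=-2s^2\varphi+2s^3\varphi',\qquad[v_3,w_3]=-s^2\varphi-s^3\varphi',
$$

and their sum is zero. Moreover,

$$
\sum_jv_jw_j'=(3-4+1)s^2\varphi=0,\qquad\sum_jv_jw_j'''=6\varphi.
$$

By (15), $\sum_j\omega(v_j,w_j)=3$. Summing (7) over the three pairs and using the linearity of $v\mapsto\theta_v$, we find

$$
\sum_{j=1}^3\big(D_{v_j}\theta_{w_j}(Z)-D_{w_j}\theta_{v_j}(Z)\big)=3\qquad\text{for all }Z\in\mathcal B.\tag{16}
$$

**Step 4: difference quotients and perturbations.** For $t>0$ and $j=1,2,3$, set

$$
g_j=g^{v_j}_t,\qquad B_j=\beta_{w_j}/t,\qquad g_{j+3}=g^{w_j}_t,\qquad B_{j+3}=-\beta_{v_j}/t.
$$

All six maps lie in $\mathrm{Diff}^\infty_c(A)$. By (16) and the uniform convergence in Step 1, we can fix $t$ so small that

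$$
\sum_{i=1}^6\big(F_{B_i}(g_i\cdot Z)-F_{B_i}(Z)\big)\ge2\qquad\text{for all }Z\in\mathcal B.
$$

With $t$ fixed, Proposition 3 provides $\varepsilon>0$ such that $|F_{B_i}(u\cdot Y)-F_{B_i}(Y)|\le1/6$ for all $u\in U_\varepsilon$, all $Y\in\mathcal B$ and all $i$. Taking $u=u_i$ and $Y=g_i\cdot Z$ gives (8). ∎

## Appendix A. Proofs of the technical lemmas

**Proof of Lemma 1.** For a unit vector $f\in H_+$, Theorem 1 gives

$$
\|af\|^2+\|cf\|^2\le K(u),\qquad\|af\|^2-\|cf\|^2=1.
$$

Hence $\|c\|^2\le(K(u)-1)/2$. The same argument on $H_-$ gives $\|b\|^2\le(K(u)-1)/2$.

Now let $f$ be a trigonometric polynomial. Then $f\circ u^{-1}\to f$ uniformly. The inner product $\langle T_uf,f\rangle$ involves only finitely many Fourier coefficients, so it tends to $\|f\|^2$. Therefore

$$
\|T_uf-f\|^2\le(K(u)+1)\|f\|^2-2\operatorname{Re}\langle T_uf,f\rangle\to0.
$$

By density and the bound on $\|T_u\|$, we obtain $T_u\to1$ strongly. Since $u^{-1}\to\mathrm{id}$ quasisymmetrically as well, (5) gives $T_u^*\to1$ strongly. ∎

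**Proof of Lemma 2.** Write $T_t=T_{g^v_t}$ and $X=X_v$. By (4) and Theorem 1, $\|T_t\|\le C$ for some constant $C$ and all $|t|\le1$. By Lemma 1, $T_t\to1$ and $T_t^*\to1$ strongly as $t\to0$. For smooth $f$, the curve $t\mapsto T_tf$ is smooth in $C^\infty(\mathbb T)$, with derivative $XT_tf=T_tXf$.

*Part 1.* The operator $J$ acts continuously on smooth functions. Differentiating $\tau\mapsto T_{t-\tau}JT_\tau f$ and integrating from $0$ to $t$, we get

$$
[J,T_t]f=\int_0^tT_{t-\tau}[J,X]T_\tau f\,d\tau
$$

for smooth $f$. Here

$$
[J,T_t]=2\begin{pmatrix}0&b_t\\-c_t&0\end{pmatrix},\qquad[J,X]=2\begin{pmatrix}0&\beta_v\\-\gamma_v&0\end{pmatrix}.
$$

The second operator is compact. So (2), applied to it and to its adjoint, shows that $\|T_\sigma[J,X]T_\tau-[J,X]\|\to0$ as $\sigma,\tau\to0$. Since smooth functions are dense in $H$, it follows that $t^{-1}[J,T_t]\to[J,X]$ in operator norm. This is Part 1.

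*Part 2.* We have $(T_t-1)e_m=\int_0^tT_\tau Xe_m\,d\tau$, and $\|Xe_m\|=O(|m|)$ by (13). Thus

$$
r_m(t):=\big\|t^{-1}(T_t-1)e_m-Xe_m\big\|
$$

tends to $0$ for each $m$, and it is $O(|m|)$ uniformly for $0<|t|\le1$. Let $M=(M_{mn})$ be a rapidly decreasing matrix. Expanding $M$ in rank-one operators and using dominated convergence gives

$$
\big\|t^{-1}(T_t-1)M-XM\big\|_1\le\sum_{m,n}|M_{mn}|\,r_m(t)\to0.\tag{17}
$$

Take $M=\beta_w$ and project onto $H_+$. This gives $(a_t-1)\beta_w/t\to\alpha_v\beta_w$ in trace norm.

For the other limit, note that $d_t^*=d_{-t}$ by (5). Apply (17) at time $-t$ with $M=\beta_w^*$, and project onto $H_-$. This gives $(d_t^*-1)\beta_w^*/t\to-\delta_v\beta_w^*$ in trace norm. Since $v$ is real, (13) shows that the matrix $\delta_v$ is skew-Hermitian. Taking adjoints, we obtain $\beta_w(d_t-1)/t\to\beta_w\delta_v$ in trace norm. ∎
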